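\documentclass[aip,jmp,amsmath,amssymb,preprint]{revtex4}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Resonance statistics of chaotic cavities with time reversal symmetry
and universality of complex symmetric matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the resonances, or poles of the time delay, of a ballistic chaotic
cavity with time reversal symmetry and many channels. They are eigenvalues of
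a complex symmetric random matrix. The local statistics of such matrices have
been conjectured to form a universality class, called AI$^\dagger$, which
differs from the Ginibre class. We construct the limiting point process as the
zero set of a random entire function built on the hard edge of a Laguerre
ensemble. We prove that it is the bulk limit for the cavity, and for complex
symmetric matrices with independent entries that have a smooth density or a
Gaussian component. The probability of two points in a disc of radius $\eps$
is shown to be of order $\eps^6\log(1/\eps)$, against $\eps^6$ for the Ginibre
process.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the results}

\subsection{Background}

The Wigner--Smith matrix $Q=-\mathrm{i}S^\dagger\partial_ES$ measures the time
that a wave spends in a scatterer with $N$ open channels. Brouwer, Frahm and
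Beenakker~\cite{BFB} found its distribution for a chaotic cavity with the help
of the following model. In the presence of time reversal symmetry ($\beta=1$),
draw $\mathcal U$ from the circular orthogonal ensemble of size $n+N$, and put
\begin{equation}\label{model}
\mathcal U=\begin{pmatrix}T&b\\ b^T&\alpha\end{pmatrix},\qquad
S(z)=\alpha+z\,b^T(1-zT)^{-1}b,\qquad z=e^{\mathrm{i}E}.
\end{equation}
The $n\times n$ block $T$ propagates the wave inside the cavity. As
$n\to\infty$, the rescaled inverse eigenvalues of $Q$ form a Laguerre
ensemble. Cunden, Mezzadri, Simm and Vivo~\cite{CMSV} obtained the
$1/N$-expansion of the moments of $Q$ for $\beta=1$ and $\beta=2$, and
conjectured that its coefficients are integers. The coefficients have since
been related to Hurwitz numbers~\cite{CDO,Ruzza}.

These results concern a single energy. The dependence on the energy is
governed by the eigenvalues $\lambda_1,\dots,\lambda_n$ of $T$, the
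\emph{resonances}, through
\begin{equation}
\Tr Q(E)=\sum_{j=1}^n\frac{1-|\lambda_j|^2}{|1-\lambda_je^{\mathrm{i}E}|^2}.
\end{equation}
Here the two symmetry classes are understood very unequally; see the
review~\cite{FS}. For $\beta=2$ the resonances form a determinantal
process~\cite{FK,ZS}, with Ginibre statistics when $N$ is large. For $\beta=1$
their mean density is known~\cite{SFT}. However, $T$ is complex symmetric, and
the Schur decomposition behind the determinantal formulae does not respect this
symmetry.

The same difficulty occurs throughout non-Hermitian random matrix theory.
Hamazaki, Kawabata, Kura and Ueda~\cite{HKKU} conjectured from numerical
evidence that complex symmetric matrices have their own universal bulk
statistics, those of class AI$^\dagger$. Matrices of size two suggest a
logarithmic correction to the cubic Ginibre repulsion~\cite{HKKU,JPP}. For the
Gaussian ensemble of this class there are results on characteristic
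polynomials~\cite{AAKP}, replica sigma models~\cite{KKR}, and the mean density
and eigenvector overlaps~\cite{AFS}. The universality theorems for
non-Hermitian matrices with independent entries~\cite{TV,MO} concern the
Ginibre class. We know of no earlier proof that a local limit exists in class
AI$^\dagger$, or that it is universal. Our purpose is to prove both.

\subsection{Main results}

Let $G=(G_{ij})_{i,j\ge1}$ be a symmetric array whose entries with $i\le j$
are independent, centred, circular complex Gaussians with
$\E|G_{ij}|^2=1+\delta_{ij}$. We write $M_{[k]}$ for the upper left
$k\times k$ corner of a matrix $M$. The Gaussian ensemble of class
AI$^\dagger$ is $n^{-1/2}G_{[n]}$. If $\sigma_1<\dots<\sigma_n$ are its
singular values, then the $x_i=\sigma_i^2$ have the Laguerre density
\begin{equation}\label{laguerre}
\mathrm{const}\cdot\prod_{i<j}|x_i-x_j|\prod_ie^{-nx_i/2}.
\end{equation}
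Hence $(n\sigma_i)_{i\ge1}$ converges in finite-dimensional distributions to a
hard edge process $0<s_1<s_2<\cdots$, see~\cite{RR}. We take $(s_i)$
independent of $G$ and define
\begin{equation}\label{zeta}
\zeta(w)=\lim_{k\to\infty}\det\bigl(1+w\,\diag(s_1,\dots,s_k)^{-1}G_{[k]}\bigr).
\end{equation}
The limit is a random entire function (Proposition~\ref{prop:zeta}). Its zeros
form a point process, which we call $\Xi$. Convergence of point processes
always means convergence in law for the vague topology.

\begin{theorem}[Resonances at $\beta=1$]\label{thm:cavity}
Let $n,N\to\infty$ with $N/n\to\mu\in(0,\infty)$, $\mu\ne1$. Fix $z_0$ with
$0<|z_0|^2<1/(1+\mu)$. Then the rescaled resonances
\[
\frac{\sqrt N}{1-|z_0|^2}\,(\lambda_j-z_0),\qquad j=1,\dots,n,
\]
converge to $\Xi$.
\end{theorem}

The disc $|z|^2\le1/(1+\mu)$ is the support of the limiting density of
resonances.

\begin{theorem}[Independent entries]\label{thm:iid}
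Let $x$ be a complex random variable with $\E x=\E x^2=0$, $\E|x|^2=1$ and
$\E|x|^4<\infty$. Assume one of the following.
\begin{enumerate}
\item[(a)] $x$ has a density $e^{-V}$, where $V\in C^2(\mathbb R^2)$ has
bounded second derivatives.
\item[(b)] $x=\sqrt{1-t}\,x'+\sqrt t\,g$, where $0<t\le1$ and $g$ is a standard
complex Gaussian independent of $x'$.
\end{enumerate}
Consider a symmetric $n\times n$ matrix whose entries on and above the diagonal
are independent, distributed as $x/\sqrt n$ off the diagonal and as
$x\sqrt{2/n}$ on it. For every $|z_0|<1$, its rescaled eigenvalues
$\sqrt n(\lambda_j-z_0)$ converge to $\Xi$.
\end{theorem}

\begin{theorem}[Level repulsion]\label{thm:repulsion}
The process $\Xi$ is simple, is invariant under the isometries of the plane,
and has intensity $1/\pi$. There are $c,C>0$ such that for $0<\eps<1/2$
\begin{equation}\label{repulsion}
c\,\eps^6\log\frac1\eps\le
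\Pb\bigl(\Xi\text{ has at least two points in }|w|<\eps\bigr)
\le C\,\eps^6\log\frac1\eps .
\end{equation}
\end{theorem}

For the Ginibre process the probability in \eqref{repulsion} is asymptotic to
$\eps^6/2$. The two classes are therefore different.

Theorems~\ref{thm:cavity} and~\ref{thm:iid} are cases of
Theorem~\ref{thm:general}, which treats the zeros of $\det(X+A(z))$ for any
random symmetric $X$ with a smooth density and any holomorphic symmetric $A$.
The entries of $X$ need not be independent, and the spectral input is purely
macroscopic. The proof removes the singular vectors of $X+A(z_0)$ one scale at
a time, and shows that the law of the remaining ones approaches Haar measure.

\subsection{The limiting characteristic polynomial}

We first record two properties of the hard edge. For an increasing sequence
$y=(y_j)_{j>R}$ with $\sum y_j^{-2}<\infty$, let $\Q_R(\cdot\,|y)$ be the
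probability measure on $0<s_1<\dots<s_R<y_{R+1}$ with density
\begin{equation}\label{Q}
Z_R^{-1}\prod_{i\le R}s_i\prod_{i<i'\le R}(s_{i'}^2-s_i^2)
\prod_{i\le R<j}\bigl(1-s_i^2/y_j^2\bigr).
\end{equation}
Almost surely $s_i/i\to\pi/2$. Moreover, given $(s_j)_{j>R}$, the first $R$
points have the law $\Q_R(\cdot\,|s)$. Both facts are proved together with
Proposition~\ref{prop:edge}.

For a finite set $I$, let $G_I$ be the corresponding principal submatrix and
$s_I=\prod_{i\in I}s_i$. Let $e_k$ be the $k$th elementary symmetric function.

\begin{proposition}\label{prop:zeta}
Conditionally on $(s_i)$, the limit \eqref{zeta} exists in $L^2$, locally
uniformly in $w$, and
\begin{equation}
\zeta(w)=\sum_Iw^{|I|}\frac{\det G_I}{s_I},\qquad
\E\bigl[|\zeta(w)|^2\,\big|\,s\bigr]
=\sum_{k\ge0}(k+1)!\,e_k(s_1^{-2},s_2^{-2},\dots)\,|w|^{2k}.
\end{equation}
\end{proposition}

\begin{proof}
The law of $G$ is invariant under
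$G_{ij}\mapsto e^{\mathrm i\theta_i+\mathrm i\theta_j}G_{ij}$, so distinct
principal minors are orthogonal. For $|I|=k$, expanding over permutations gives
$\E|\det G_I|^2=\sum_\pi2^{\#\mathrm{cycles}(\pi)}=(k+1)!$. Since
$e_k(1,2^{-2},3^{-2},\dots)=\pi^{2k}/(2k+1)!$, we have
\begin{equation}\label{summable}
\sum_I(C|I|)^{|I|}\prod_{i\in I}(ci)^{-2}<\infty\qquad\text{for all }c,C>0 .
\end{equation}
As $\inf s_i/i>0$, the series converges in $L^2$ on every circle. By Cauchy's
formula it converges locally uniformly.
\end{proof}

\begin{rmk}
Symmetric functions of the inverse eigenvalues of a Laguerre ensemble thus
control the resonances, as they control the moments of $Q$. Entire limits of
characteristic polynomials go back to~\cite{CNN}. A similar expansion in
orthogonal minors was used in~\cite{BCG}, outside the spectrum.
\end{rmk}

\section{Level repulsion and the origin of the logarithm}

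The logarithm in \eqref{repulsion} can be seen in the truncation
$s_1s_2+w(s_2G_{11}+s_1G_{22})+w^2\det G_{[2]}$. Both roots are of order $\eps$
when $s_1\lesssim\eps^2/s_2$ and $|G_{11}|\lesssim\eps/s_2$. Every dyadic range
of $s_2$ between $\eps$ and $1$ then contributes about $\eps^6$ to the
probability. The proof controls the remaining terms of $\zeta$. It uses
Theorem~\ref{thm:general}, which does not depend on this section.

\begin{proof}[Proof of Theorem~\ref{thm:repulsion}]
Rotations and reflections come from $G\mapsto e^{\mathrm i\theta}G$ and
$G\mapsto\bar G$. For translations, apply Theorem~\ref{thm:general} to the
Gaussian ensemble at $z_0=0$, once with $A(z)=-z$ and once with
$A(z)=-z-a/\sqrt n$.

\emph{Conditioning.} Let $k\in\{1,2\}$, condition on $(s_j)_{j>k}$, and put
$\ell^{-2}=\sum_{j>k}s_j^{-2}$. Since
\[
1-s^2/\ell^2\le\prod_{j>k}(1-s^2/s_j^2)_+\le e^{-s^2/\ell^2},
\]
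the constant $Z_k$ in \eqref{Q} is comparable to $\ell^{k(k+1)}$. We claim that
\begin{equation}\label{Zk}
\E Z_1^{-1}=1,\qquad \E Z_2^{-1}<\infty .
\end{equation}
Translating all the $x_i$ in \eqref{laguerre} gives $\Pb(s_1>u)=e^{-u^2/2}$.
Letting $u\to0$ in the density of $s_1$ proves the first identity, by monotone
convergence. For the second, let
$\mathcal Z_n(a)=\int\prod|x_i-x_j|\prod x_i^ae^{-x_i}dx_i$. Selberg's
formula~\cite{Forrester} gives
$\mathcal Z_{n-2}(2)/\mathcal Z_n(0)=\mathrm{const}\cdot(n+1)$. If $x_i$ is one
of the two smallest points and $x_j$ is not, then $|x_j-x_i|\le x_j$. This
yields $\Pb(s_2<u)\le Cu^6$, and Fatou's lemma completes the proof of
\eqref{Zk}.

Rescale $s$, $w$ and $\eps$ so that $\ell=1$. For $J\subset\{1,\dots,k\}$ let
\[
f_J(w)=\sum_{I\subset\{k+1,k+2,\dots\}}w^{|I|}\frac{\det G_{J\cup I}}{s_I},
\qquad\text{so that}\qquad \zeta=\sum_J\frac{w^{|J|}f_J}{s_J}.
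\]
Now $e_m((s_j^{-2})_{j>k})\le1/m!$. By orthogonality and Gaussian
hypercontractivity, the coefficient of $w^m$ in $f_J$ has $L^6$ norm at most
$C^{m+1}$. Also $f_J$ is affine in $G_{11}$. Hence there are an absolute
constant $c_0>0$ and a variable $M\ge1$, independent of $G_{11}$ and of
$s_1,\dots,s_k$, such that
\begin{equation}
\max_J\sup_{|w|\le c_0}|f_J(w)|\le M':=M(1+|G_{11}|),\qquad \E M^6\le C .
\end{equation}

\emph{One point.} Take $k=1$. Then $s_1\zeta=s_1f_\emptyset+wf_{\{1\}}$, with
$f_\emptyset(0)=1$ and $f_{\{1\}}(0)=G_{11}$. Fix $G$. By Rouch\'e's theorem,
when $\eps M'$ is small there is a zero in $|w|<\eps$ exactly when
$s_1<\eps|G_{11}|$, up to a range of $s_1$ of length $O(\eps^2M'^2)$. In the
original units, the conditional probability of such a zero, divided by
$\eps^2$, therefore tends to $|G_{11}|^2/(2Z_1)$. This ratio is always at most
$CM'^2/\ell^2$. By \eqref{Zk} and dominated convergence,
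\begin{equation}\label{onepoint}
\Pb(\Xi\text{ has a point in }|w|<\eps)\sim\eps^2 .
\end{equation}

\emph{Two points, upper bound.} Take $k=2$ and
\[
P(w)=s_1s_2\zeta(w)
=s_1s_2f_\emptyset+w\bigl(s_2f_{\{1\}}+s_1f_{\{2\}}\bigr)+w^2f_{\{1,2\}} .
\]
Suppose that $P$ has two zeros in $|w|<\eps\le c_0/2$. Dividing them out and
using the maximum principle, we get
\[
s_1s_2=|P(0)|\le C\eps^2(1+s_2)^2M',\qquad |P'(0)|\le C\eps(1+s_2)^2M'.
\]
Here $P'(0)$ is $s_2G_{11}$ plus terms that do not involve $G_{11}$. The
density of $(s_1,s_2)$ is at most $Cs_1s_2^3e^{-s_2^2}$, so the region
$s_2\le\eps$ contributes $O(\eps^6)$. In the region $s_2>\eps$, split according
to $m-1\le|G_{11}|<m$, and integrate first over $G_{11}$ and then over $s_1$.
The contribution is at most
\[
C\sum_{m\ge1}m^4e^{-(m-1)^2/2}\,\E M^4\int_\eps^\infty
\Bigl(\frac{\eps^2}{s_2}\Bigr)^2\Bigl(\frac{\eps}{s_2}\Bigr)^2
(1+s_2)^8s_2^3e^{-s_2^2}\,ds_2\le C\eps^6\log(e+1/\eps).
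\]
In the original units the bound reads $C(\eps/\ell)^6\log(e+\ell/\eps)$, and it
is trivial when $\eps/\ell>c_0/2$. Since $\E\ell^{-6}<\infty$ by \eqref{Zk},
the upper bound in \eqref{repulsion} follows.

\emph{Two points, lower bound.} For a large constant $M_0$, the event
$\{M\le M_0,\ |G_{12}|\ge1\}$ has probability bounded below. On this event
suppose that
\[
\eps\le s_2\le c_1,\qquad s_1\le c_1\eps^2/s_2,\qquad |G_{11}|\le c_1\eps/s_2,
\]
with $c_1$ small in terms of $M_0$. Then $|f_{\{1,2\}}|\ge1/2$ on
$|w|\le\eps$, and the other terms of $P$ are $O(c_1M_0\eps^2)$ on $|w|=\eps$.
So $P$ has two zeros in the disc. These conditions have probability at least
$c\eps^6\int_\eps^{c_1}ds_2/s_2$. Restricting $\ell$ to a compact interval of
positive probability proves the lower bound.

Finally, stationarity and the upper bound show that $\Xi$ is simple. Korolyuk's
theorem~\cite{DVJ} and \eqref{onepoint} then give the intensity.
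\end{proof}

\section{Zeros of random symmetric determinants}

\subsection{Technical results}

Let $\Sym_n$ be the space of complex symmetric $n\times n$ matrices, with the
real inner product $\re\Tr XY^\dagger$. The operator and Hilbert--Schmidt norms
are $\|\cdot\|$ and $\|\cdot\|_2$. We consider $Y(z)=X+A(z)$ for $z$ in a fixed
open disc $\mathcal D$. The following is assumed, with $K$ independent of $n$.
\begin{enumerate}
\item[(H1)] $X$ has a density on $\Sym_n$ proportional to $e^{-nF}$, where
$F\in C^2$ and $-K\le\nabla^2F\le K$. With probability tending to one,
$\|X\|+\|\nabla F(X)\|\le K$.
\item[(H2)] $A:\mathcal D\to\Sym_n$ is holomorphic and independent of $X$. With
probability tending to one, $\sup_{\mathcal D}\|A\|\le K$.
\item[(H3)] For each $z\in\mathcal D$, the empirical distribution of the
singular values of $Y(z)$ converges in probability to a deterministic measure
$\nu_z$, and $t/K\le\nu_z([0,t])\le Kt$ for $0<t\le1/K$.
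\end{enumerate}

\begin{theorem}[Universality]\label{thm:general}
Assume (H1)--(H3), and let $\phi(z)=\int\log\sigma\,d\nu_z(\sigma)$. The
distribution $\varrho=\Delta\phi/2\pi$ is a continuous function on
$\mathcal D$. If $\varrho(z_0)>0$ and $\lambda_j$ are the zeros of $\det Y(z)$,
then the points $\sqrt{\pi n\varrho(z_0)}\,(\lambda_j-z_0)$ converge to $\Xi$.
\end{theorem}

We fix $z_0$ and work on the event in (H2). Unless stated otherwise, constants
depend only on $K$ and on the distance from $z_0$ to $\partial\mathcal D$. The
symbol $o(1)$ refers to $n\to\infty$ with all other parameters fixed.

Write the Takagi factorization $Y=Y(z_0)=U\Sigma U^T$, where $U$ is unitary,
$\Sigma=\diag(\sigma_1<\dots<\sigma_n)$, and the columns of $U$ carry
independent random signs. Given $A$, the configuration $\omega=(\sigma,U)$ has
the density
\begin{equation}\label{density}
p(\omega)\propto\prod_i\sigma_i\prod_{i<j}(\sigma_j^2-\sigma_i^2)\;
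e^{-nF(U\Sigma U^T-A(z_0))}
\end{equation}
with respect to Lebesgue measure times Haar measure. Put
\begin{gather*}
B=U^\dagger\nabla F(X)\bar U,\qquad
\Gamma=\sqrt n\,U^\dagger A'(z_0)\bar U,\\
h(\eta)=\frac1n\sum_i\frac{\eta}{\sigma_i^2+\eta^2},\qquad
\mathcal N(t)=\#\{i:\sigma_i\le t\}.
\end{gather*}
The matrix $B$ measures the failure of $U$ to be Haar distributed. The first
result says that this failure disappears at the bottom of the singular spectrum.

\begin{proposition}[Decay of the gradient]\label{prop:local}
There are $\Lambda,C>0$ and $\gamma\in(0,1)$ such that, for every large fixed
$R_*$, the following hold with probability at least $1-C/R_*-o(1)$:
\begin{align}
&i/\Lambda\le n\sigma_i\le\Lambda i &&(R_*\le i\le n/\Lambda),\label{loc1}\\
&\|B_{[R]}\|\le C(R/n)^\gamma &&(R_*\le R\le n),\label{loc2}\\
&|h(\eta)-h(\eta')|\le C\bigl(\eta'^{\,\gamma}+(n\eta)^{-1/2}\bigr)
&&(R_*/n\le\eta\le\eta'\le1).\label{loc3}
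\end{align}
\end{proposition}

By (H3), $h(\eta)$ converges in probability for each fixed $\eta>0$. By
\eqref{loc3} its limit equals $\m+O(\eta^\gamma)$ for a constant $\m$, and
$1/C\le\m\le C$.

Let $\mathcal F_R$ be the $\sigma$-field generated by $A$, by
$(\sigma_j)_{j>R}$, and by the coset $\{U(V\oplus1):V\in\mathrm U(R)\}$.

\begin{proposition}[Hard edge]\label{prop:edge}
Fix a large $R$. On an $\mathcal F_R$-measurable event of probability at least
$1-C/R-o(1)$, the conditional law of $((n\sigma_i)_{i\le R},U)$ is within $o(1)$,
in total variation, of the product of $\Q_R(\cdot\,|n\sigma)$ and Haar measure
on the coset. Moreover $(\m n\sigma_i)_{i\ge1}$ converges to $(s_i)_{i\ge1}$ in
finite-dimensional distributions.
\end{proposition}

Next, take the Schur complement of $nU^\dagger Y(z_0+w/\sqrt n)\bar U$ onto its
first $R$ coordinates. As a power series in $w$ it has the form
\begin{equation}\label{schur}
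n\Sigma_{[R]}+\mathsf M_R(w),\qquad
\mathsf M_R(w)=w\Gamma_{[R]}+\mathsf E_R(w),\qquad \mathsf E_R(w)=O(w^2).
\end{equation}
For matrix power series we use the submultiplicative norm
$\|\sum_kM_kw^k\|_{(r)}=\sum_k\|M_k\|r^k$.

\begin{proposition}[Elimination]\label{prop:elim}
The density $\varrho$ is continuous. Fix $r>0$ and a large $R$. With
probability at least $1-\eps_R-o(1)$, where $\eps_R\to0$ as $R\to\infty$,
\begin{equation}\label{elim}
\|\Gamma_{[R]}\|^2\le CR,\qquad
\Bigl|\frac{\m^2}{R^2}\|\Gamma_{[R]}\|_2^2-\pi\varrho(z_0)\Bigr|\le CR^{-1/8},
\qquad\|\mathsf E_R\|_{(r)}\le C_r,
\end{equation}
and in $|w|\le r$ the determinants of $Y(z_0+w/\sqrt n)$ and of \eqref{schur}
have the same zeros, with multiplicities. The constant $C_r$ does not depend on
$R$.
\end{proposition}

\begin{rmk}
Conditioning on distant eigenvalues is the method of local measures
of~\cite{BEY}. Bounding moments of a loop equation in order to reach the
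microscopic scale is an idea we take from~\cite{BMP}. The additional
ingredient here is the control of singular vectors by the two lemmas below.
\end{rmk}

\subsection{Proof of the technical results}

\subsubsection{Rotations of rank two}

Given $R\le n$ and $\Lambda,b>0$, define
\begin{equation}
\mathcal G=\mathcal G(R,b)=\{\sigma_R\le\Lambda R/n,\ \|B_{[R]}\|\le b\},
\qquad \kappa=8\Lambda b+8K\Lambda^2R/n .
\end{equation}
A \emph{move} is a bijection of configurations that fixes $\sigma$, preserves
Haar measure on each coset, and sends $U$ to $U(V\oplus1)$, where
$V\in\mathrm U(R)$ and $\operatorname{rank}(V-1)\le2$. The matrix $V$ may depend
on $\omega$.

\begin{lemma}\label{lem:move}
Let $\mathsf T$ be a random move, independent of $\omega$. For every event
$\mathcal E\subset\mathcal G$,
\[
\Pb(\mathcal E\,|\,\mathcal F_R)\le e^{\kappa R}
\sup_\omega\Pb_{\mathsf T}(\mathsf T\omega\in\mathcal E).
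\]
\end{lemma}

\begin{proof}
A move or its inverse changes $Y$ by $U(\Delta\oplus0)U^T$, where $\Delta$ is
an $R\times R$ matrix of rank at most $4$ and norm at most $2\sigma_R$. Starting
from a point of $\mathcal G$, Taylor's formula shows that $nF$ increases by at
most $n(8b\sigma_R+8K\sigma_R^2)\le\kappa R$. Thus
$p(\mathsf T\omega)\le e^{\kappa R}p(\omega)$ whenever
$\mathsf T\omega\in\mathcal G$. On each fibre of $\mathcal F_R$,
\[
\int1_{\mathcal E}\,p
=\int1_{\mathcal E}(\mathsf T\omega)\,p(\mathsf T\omega)\,d\omega
\le e^{\kappa R}\int1_{\mathcal E}(\mathsf T\omega)\,p(\omega)\,d\omega .
\]
Now average over $\mathsf T$.
\end{proof}

The factor is $e^{\kappa R}$, which is small enough to compete with deviation
estimates for a single random vector. We use two such estimates. Let $u$ be
uniform on the unit sphere of $\mathbb C^R$. If $M\in\Sym_R$ and $1/2<q<1$, then
\begin{equation}\label{beta}
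\Pb\bigl(\re u^\dagger M\bar u>q\|M\|\bigr)\le\bigl(4q(1-q)\bigr)^{R/2}.
\end{equation}
Indeed, in a Takagi basis $\re u^\dagger M\bar u\le\|M\|\,|\re u|^2$. The
variable $|\re u|^2$ has the Beta$(R/2,R/2)$ law, and \eqref{beta} is its
Chernoff bound. Secondly, for a real quadratic form $\mathsf Q$ and
$\lambda>0$, the Hanson--Wright inequality~\cite{Vershynin} gives
\begin{equation}\label{HW}
\Pb\Bigl(|\mathsf Q(u)-\E\mathsf Q(u)|>
C\bigl(\sqrt{\lambda/R}\,\|\mathsf Q\|_2+\lambda\|\mathsf Q\|\bigr)\Bigr)
\le2e^{-\lambda R}.
\end{equation}
We also use that $\|M\|=\max_{|x|=1}\re x^\dagger M\bar x$ for symmetric $M$.
The maximum over an $\eps$-net of the sphere is at least $(1-2\eps)\|M\|$, and
in $\mathbb C^{k}$ such a net needs at most $(1+2/\eps)^{2k}$ points.

Call a $\Sym_R$-valued function $M$ of $A$, $(\sigma_j)_{j>R}$ and $U$
\emph{covariant} if it becomes $V^\dagger M\bar V$ when $U$ is replaced by
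$U(V\oplus1)$, for every $V\in\mathrm U(R)$. Its norms are then
$\mathcal F_R$-measurable. The matrix $\Gamma_{[R]}$ and the coefficients of
$\mathsf E_R$ are covariant.

\begin{lemma}\label{lem:compress}
The following bounds hold conditionally on $\mathcal F_R$.
\begin{enumerate}
\item[(a)] For each $C_0$ there are $q,\theta\in(0,1)$ such that, if
$\kappa\le C_0$ and $R'\le\theta R$, then
\[
\Pb\bigl(\mathcal G,\ \|B_{[R']}\|>qb+16K\Lambda R/n\bigr)\le e^{-R}.
\]
\item[(b)] Let $M$ be covariant, $R=LR'$ and $\kappa\le1/L$. There is an
absolute constant $C_1$ such that on $\mathcal G$, outside an event of
probability $2e^{-R'}$,
\[
\|M_{[R']}\|\le C_1\bigl((LR)^{-1/2}\|M\|_2+L^{-1}\|M\|\bigr)
\le2C_1L^{-1/2}\|M\|.
\]
\item[(c)] Let $M$ be covariant and $\lambda=\kappa+R^{-1/2}\le1$. On
$\mathcal G$, outside an event of probability $CR^2e^{-\sqrt R}$, we have for
all $a,a'\le R$
\[
\Bigl|\sum_{i\le a,\ j\le a'}|M_{ij}|^2-\frac{aa'}{R^2}\|M\|_2^2\Bigr|
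\le CR\sqrt\lambda\,\|M\|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a fixed unit vector $x\in\mathbb C^R$, let $\mathsf T_x$ be the move in
which $V$ sends $x$ to an independent uniform vector $u$ and acts trivially on
the orthogonal complement of $x$ and $u$.

(a) Put $d=4K\Lambda R/n$. When $\sigma_R\le\Lambda R/n$, a move changes $Y$ by
at most $4\Lambda R/n$ in the norm $\|\cdot\|_2$, so it changes $\nabla F$ by at
most $d$. Thus it sends $B_{[R]}$ to $V^\dagger B_{[R]}\bar V$, up to an error of
norm at most $d$. In particular, if $\mathsf T_x\omega\in\mathcal G$ for some
$u$, then $\|B_{[R]}(\omega)\|\le b+d$. Choose $q_1\in(1/2,1)$ with
$(4q_1(1-q_1))^{1/2}\le e^{-C_0-2}$. Lemma~\ref{lem:move} and \eqref{beta} give
\[
\Pb\bigl(\mathcal G,\ \re x^\dagger B_{[R]}\bar x>q_1(b+d)+d\bigr)\le e^{-2R}.
\]
Choose $\eps\le1/4$ with $q=q_1/(1-2\eps)<1$, and then $\theta$ with
$(1+2/\eps)^{2\theta}\le e$. A union bound over an $\eps$-net of the sphere of
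$\mathbb C^{R'}$ proves (a).

(b) Apply Lemma~\ref{lem:move} with $\mathsf T_x$, and \eqref{HW} with
$\lambda=7/L$, to the centred form $\re u^\dagger M\bar u$. Sum over a
$1/4$-net of the sphere of $\mathbb C^{R'}$. The total probability is at most
$2\cdot9^{2R'}e^{R'-7R'}\le2e^{-R'}$.

(c) Fix $j$ and let $\mathbf e_j$ be the $j$th basis vector. The move
$\mathsf T_{\mathbf e_j}$ and \eqref{HW} give on $\mathcal G$, outside
probability $Ce^{-\sqrt R}$,
\[
|M\mathbf e_j|^2=R^{-1}\|M\|_2^2+O(\sqrt\lambda\,\|M\|^2),\qquad
|M_{jj}|^2\le C\lambda\|M\|^2 .
\]
Let $y=M\mathbf e_j-M_{jj}\mathbf e_j$. A matrix $V$ in the stabilizer
$\mathrm U(R-1)$ of $\mathbf e_j$ sends $y$ to $V^\dagger y$. In each coset of
this stabilizer choose a base point $U_0$, and let $y_0$ be its value of $y$.
Let $V_1\in\mathrm U(R-1)$ be random, with $\operatorname{rank}(V_1-1)\le2$ and
with $V_1^\dagger y_0$ uniform on the sphere of radius $|y_0|$ in
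$\mathbf e_j^\perp$. Then
$U_0(V\oplus1)\mapsto U_0(V_1V\oplus1)$ is a move, and it makes $y$ uniform on
that sphere. Hence, outside the same order of probability,
$\sum_{i\le a}|y_i|^2=(a/R+O(\sqrt\lambda))|y|^2$. Take a union bound over $j$
and $a$, and sum over $j\le a'$.
\end{proof}

\subsubsection{Singular values}

We use an elementary observation. Suppose that $h$ is bounded above and below
by positive constants on $[\eta_1,1]$. Then
\begin{equation}\label{counting}
\mathcal N(t)\le Cnt\quad(t\ge\eta_1),\qquad
\mathcal N(t)\ge nt/C\quad(C\eta_1\le t\le1/C).
\end{equation}
The first bound follows from $\mathcal N(t)\le2nt\,h(t)$. For the second, the
singular values above $C'\eta$ contribute $O(1/C'+\eta)$ to $h(\eta)$, by the
first bound. Conversely, the bounds in (H3) imply that the limit of $h(\eta)$
lies in a fixed interval $[3c_*,C_*/3]$, with $c_*>0$, for all $0<\eta\le1$.

\begin{proof}[Proof of Proposition~\ref{prop:local}]
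Let $\eta_l=2^{-l}$, and let $\mathcal H_l$ be the event that
$c_*\le h\le C_*$ on $[\eta_l,1]$. By \eqref{counting} we can fix $\Lambda$ so
that, on $\mathcal H_l$, the bounds \eqref{loc1} hold for
$\Lambda n\eta_l\le i\le n/\Lambda$. We shall prove by induction that
$\mathcal H_l$ holds as long as $n\eta_l\ge R_*$.

\emph{The gradient.} Take $q,\theta$ from Lemma~\ref{lem:compress}(a) with
$C_0=16\Lambda K+8K\Lambda^2$. Define
\[
R_0=\lfloor\delta_0n\rfloor,\quad R_{j+1}=\lfloor\theta R_j\rfloor,\qquad
b_0=K,\quad b_{j+1}=qb_j+16K\Lambda R_j/n .
\]
For small $\delta_0$ we have $b_j\le2K$, so the lemma applies at every step.
Since $b_j$ decays geometrically, $b_j\le C(R_j/n)^\gamma$ for some
$\gamma\in(0,1)$. Discard the event $\|\nabla F\|>K$ and the exceptional events
of the lemma at the scales $R_j\ge R_*$. Their total probability is at most
$Ce^{-R_*}+o(1)$. The norm $\|B_{[R]}\|$ increases with $R$. Therefore, whenever
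$n\eta_l\ge R_*$,
\begin{equation}\label{Bbound}
\mathcal H_l\ \Longrightarrow\
\|B_{[R]}\|\le C(\eta_l+R/n)^\gamma\ \text{ and }\
|B_{ii}|\le C(\eta_l+\sigma_i)^\gamma\quad\text{for all }R,i .
\end{equation}

\emph{The loop equation.} On $\Sym_n$ consider the vector field
$Z=Y(Y^\dagger Y+\eta^2)^{-1}$. It fixes $U$ and moves $\sigma_i$ with velocity
$\sigma_i/(\sigma_i^2+\eta^2)$. Using the Jacobian in \eqref{density}, we find
\begin{equation}\label{loop}
D(\eta):=\operatorname{div}Z-n\nabla F\cdot Z
=n^2h(\eta)^2+\sum_i\frac{\eta^2}{(\sigma_i^2+\eta^2)^2}-n^2J(\eta),
\end{equation}
where
\[
J(\eta)=\frac1n\sum_i\frac{\sigma_i\re B_{ii}}{\sigma_i^2+\eta^2}.
\]
For a smooth bounded field $\tilde Z$ with bounded derivatives, two
integrations by parts give
\begin{equation}\label{ibp}
\E(\operatorname{div}\tilde Z-n\nabla F\cdot\tilde Z)^2
=\E\bigl[\Tr(d\tilde Z)^2+n\,\tilde Z\cdot\nabla^2F\,\tilde Z\bigr].
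\end{equation}
Take $\eta\in[\eta_{l+1},\eta_l]$ and $\tilde Z=\chi(h(\eta_l))Z$, where $\chi$
is a smooth cutoff equal to $1$ on $[0,C_*]$ and to $0$ beyond $2C_*$. The
differential of $Z$ is
\[
dZ[\Delta]=\eta^2(YY^\dagger+\eta^2)^{-1}\Delta\,(Y^\dagger Y+\eta^2)^{-1}
-Z\Delta^\dagger Z .
\]
On the support of the cutoff,
\[
\|Z\|_2^2\le Cn/\eta,\qquad \|dZ\|_2^2\le Cn^2/\eta^2,\qquad
\|\nabla h(\eta_l)\|_2^2\le C/(n\eta^3).
\]
So \eqref{ibp} is at most $Cn^2/\eta^2$ when $n\eta_l\ge1$. The same estimates
hold for $\eta\partial_\eta Z$. By the Sobolev inequality on
$[\eta_{l+1},\eta_l]$ and Chebyshev's inequality,
\[
\Pb\Bigl(h(\eta_l)\le C_*,\
\sup_{[\eta_{l+1},\eta_l]}|D|>n^2(n\eta_l)^{-1/2}\Bigr)\le\frac C{n\eta_l}.
\]
Discard these events for all $l$ with $n\eta_l\ge R_*$, at a total cost $C/R_*$.

\emph{The induction.} Assume $\mathcal H_l$ and let
$\eta\in[\eta_{l+1},\eta_l]$. By \eqref{Bbound} and \eqref{counting},
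\[
|J(\eta)-J(\eta_l)|\le\frac Cn\sum_i
\frac{\eta_l^2}{(\sigma_i+\eta_l)^{3-\gamma}}\le C\eta_l^\gamma .
\]
The sum displayed in \eqref{loop} is $O(n/\eta_l)$. It follows that
\begin{equation}\label{increment}
|h(\eta)^2-h(\eta_l)^2|\le C\bigl(\eta_l^\gamma+(n\eta_l)^{-1/2}\bigr).
\end{equation}
Choose $l_0$ and $R_*$ so large that the sum of the right-hand sides, over
$l\ge l_0$ with $n\eta_l\ge R_*$, is less than $c_*^2$. By (H3), with
probability $1-o(1)$ we have $2c_*\le h\le C_*/2$ on $[\eta_{l_0},1]$. Then
\eqref{increment} propagates $\mathcal H_l$ down to $n\eta_l\approx R_*$. This
proves \eqref{loc1} and \eqref{loc2}, after $R_*$ is changed by a constant
factor. Summing \eqref{increment} proves \eqref{loc3}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:edge}]
Apply Proposition~\ref{prop:local} with $R_*=R$. Consider a fibre of
$\mathcal F_R$ that contains a configuration satisfying \eqref{loc1} and
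\eqref{loc2}. Any other point of the fibre differs from this one by a matrix of
norm at most $2\sigma_{R+1}=O(R/n)$ in the $R\times R$ corner. By Taylor's
formula, the oscillation of $nF$ over the fibre is
$O(R^2(R/n)^\gamma+R^3/n)=o(1)$. The first assertion now follows from
\eqref{density}.

By \eqref{loc3}, with probability close to one, $h$ is uniformly close to $\m$
on $[R/n,\delta]$ if $R$ is large and $\delta$ is small. We next use a Tauberian
fact. If measures $\mu_k$ on $[0,\infty)$ satisfy
$\int\eta(\sigma^2+\eta^2)^{-1}d\mu_k\to\m$ for every $\eta>0$, then they
converge vaguely to $(2\m/\pi)\,d\sigma$. This is the continuity theorem for
the Stieltjes transforms of the symmetrized measures. Apply it to dilations of
the singular value distribution. For each $\eps>0$ we obtain $R$ and $\delta$
such that
\begin{equation}\label{rigid}
\Pb\Bigl(\Bigl|\frac{2\m\,n\sigma_j}{\pi j}-1\Bigr|\le\eps
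\ \text{ for }R\le j\le\delta n\Bigr)\ge1-\eps-o(1).
\end{equation}

The kernel $(v^2-u^2)_+$ is totally positive of order two for $u,v>0$. The
Holley inequality for such densities~\cite{KR} implies that $\Q_R(\cdot\,|y)$
is stochastically increasing in $y$. It is also covariant under dilations.
Deleting the points $y_j$ with $j>\delta n$ changes its density by a factor
$1+o(1)$, both for $y=n\sigma$ and for $y^0_j=\pi j/2$. So, up to an error
$\eps+C/R+o(1)$ in total variation, the law of $(\m n\sigma_i)_{i\le R}$ lies
stochastically between the dilates of $\Q_R(\cdot\,|y^0)$ by $1-\eps$ and by
$1+\eps$.

These two measures do not depend on the ensemble. The same bounds apply to the
Gaussian ensemble with $A(z)=-z$ and $z_0=0$, for which $\m=1$. Letting
$n\to\infty$ and then $\eps\to0$, with $R\to\infty$, proves the second assertion.

For the Gaussian ensemble, \eqref{rigid} gives $s_j/j\to\pi/2$ almost surely.
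Its conditional law at finite $n$ is \eqref{Q} with the extra factor
$\exp(-\sum_{i\le R}s_i^2/2n)$. The tails of $\sum_j(n\sigma_j)^{-2}$ are
uniformly small by \eqref{loc1}. We may therefore pass to the limit, and obtain
the conditional law $\Q_R(\cdot\,|s)$ for every $R\ge1$.
\end{proof}

\subsubsection{Elimination of scales}

\begin{proof}[Proof of Proposition~\ref{prop:elim}]
Work on the event of Proposition~\ref{prop:local} with $R_*=R$. Fix an integer
$L$ with $2C_1L^{-1/2}\le1/4$, and a small constant $\delta_1$. We now use the
scales
\[
R_j=RL^{J-j}\quad(0\le j\le J),\qquad \delta_1n/L<R_0\le\delta_1n .
\]
At scale $R_j$ the event $\mathcal G$ holds with
$\kappa_j\le C(R_j/n)^\gamma$. Put $\lambda_j=\kappa_j+R_j^{-1/2}$. The sum
$\sum_j\sqrt{\lambda_j}$ is as small as we wish if $\delta_1$ is small and $R$
is large. The exceptional events of Lemma~\ref{lem:compress}(b),(c) at these
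scales have a total probability that tends to zero as $R\to\infty$, uniformly in
$n$. We discard them.

\emph{The linear term.} Let $u_j=\|\Gamma_{[R_j]}\|^2/R_j$ and
$v_j=\|\Gamma_{[R_j]}\|_2^2/R_j^2$. Then $v_0\le u_0\le C$, and the lemma gives
\[
u_{j+1}\le2C_1^2v_j+u_j/2,\qquad
|v_{j+1}-v_j|\le CL^2\sqrt{\lambda_j}\,u_j .
\]
The first inequality yields $\max u_j\le u_0+4C_1^2\max v_j$. Inserting this in
the second and summing, we get
\begin{equation}\label{uv}
u_j,\,v_j\le C,\qquad |v_j-v_J|\le C\bigl((R_j/n)^{\gamma/2}+R^{-1/4}\bigr).
\end{equation}

\emph{The remainder.} If $R''<R'$ and
$\|\mathsf M_{R'}\|_{(r)}\le n\sigma_{R''+1}/2$, then the block eliminated in
passing from $R'$ to $R''$ is invertible for $|w|\le r$. Its Neumann series gives
\begin{equation}\label{neumann}
\|\mathsf E_{R''}\|_{(r)}\le\|(\mathsf E_{R'})_{[R'']}\|_{(r)}
+\frac{2\|\mathsf M_{R'}\|_{(r)}^2}{n\sigma_{R''+1}} .
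\end{equation}
Cauchy's estimates for $A$ give $\|\mathsf M_n\|_{(r)}\le C_r\sqrt n$ and
$\|\mathsf E_n\|_{(r)}\le C_r$. Since $\sigma_{R_0+1}\ge1/C$, we obtain
$\|\mathsf E_{R_0}\|_{(r)}\le C_r$.

Apply Lemma~\ref{lem:compress}(b) to each coefficient of $\mathsf E_{R_j}$. The
contribution of each coefficient to $\|\mathsf E_{R_j}\|_{(r)}$ is
$\mathcal F_{R_j}$-measurable. By Markov's inequality, outside probability
$8e^{-R_{j+1}}$, the coefficients for which (b) fails carry at most a quarter of
this norm. The others shrink by a factor at least four. With
$f_j=\|\mathsf E_{R_j}\|_{(r)}$, it follows from \eqref{loc1}, \eqref{uv} and
\eqref{neumann} that
\[
f_{j+1}\le f_j/2+C_r(1+f_j^2/R_j).
\]
For $R$ large in terms of $r$, induction shows that $f_j\le C_r$, with a new
constant. The same induction verifies the hypothesis of \eqref{neumann}, because
$\|\mathsf M_{R_j}\|_{(r)}\le C_r\sqrt{R_j}$. Every eliminated block is thus
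invertible for $|w|\le r$, which proves the statement about the zeros.

\emph{The density.} Let
$\phi_{n,\eta}(z)=(2n)^{-1}\log\det(\eta^2+Y(z)Y(z)^\dagger)$ and
$\varrho_{n,\eta}=\Delta\phi_{n,\eta}/2\pi$. With
$\varphi(t)=\eta/(t^2+\eta^2)$, differentiation gives
\begin{equation}\label{brown}
\pi\varrho_{n,\eta}(z_0)
=\frac1{n^2}\sum_{i,j}\varphi(\sigma_i)\varphi(\sigma_j)|\Gamma_{ij}|^2
=\frac1{n^2}\iint\varphi'(t)\varphi'(t')\,
W\bigl(\mathcal N(t),\mathcal N(t')\bigr)\,dt\,dt',
\end{equation}
where $W(a,a')=\sum_{i\le a,\,j\le a'}|\Gamma_{ij}|^2$ and the integrals run
over $(0,\infty)$. Replacing $W(a,a')$ by $aa'$ turns the right-hand side into
$h(\eta)^2$.

Let $m=\max(a,a')\ge R$. By \eqref{uv},
$W(a,a')\le\min(a,a')\|\Gamma_{[m]}\|^2\le Caa'$. By
Lemma~\ref{lem:compress}(c) at the smallest scale $R_j\ge m$, and by \eqref{uv},
\[
|W(a,a')-v_Jaa'|\le Cm^2\bigl((m/n)^{\gamma/2}+R^{-1/4}\bigr).
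\]
Both bounds are trivial for $m>R_0$. Their geometric mean gives
\[
|W(a,a')-v_Jaa'|\le C\sqrt{aa'}\,m\bigl((m/n)^{\gamma/4}+R^{-1/8}\bigr).
\]
Insert this in \eqref{brown}, using $\mathcal N(t)\le C(nt+R)$ and
$|\varphi'(t)|\le C\eta(t+\eta)^{-3}$. The range $m<R$ contributes $o(1)$. For
fixed $\eta\le1$ we obtain
\begin{equation}\label{brown2}
\pi\varrho_{n,\eta}(z_0)=v_Jh(\eta)^2+O(\eta^{\gamma/4}+R^{-1/8})+o(1).
\end{equation}

By (H3), $\phi_{n,\eta}(z)$ converges in probability to
$\phi_\eta(z)=\frac12\int\log(\sigma^2+\eta^2)\,d\nu_z$. For fixed $\eta$, its
derivatives in $z,\bar z$ of every order are locally bounded, uniformly in $n$,
with probability tending to one. Hence $\varrho_{n,\eta}$ converges to the
continuous function $\varrho_\eta=\Delta\phi_\eta/2\pi$. Use \eqref{brown2} for
two values $\eta'<\eta$ and let $R\to\infty$. This gives
$|\varrho_\eta-\varrho_{\eta'}|\le C\eta^{\gamma/4}$, locally uniformly in
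$\mathcal D$. By (H3), $\phi_\eta\to\phi$ uniformly as $\eta\to0$. Therefore
$\varrho=\lim\varrho_\eta$ is continuous. Finally, \eqref{brown2} with $\eta$
small in terms of $R$ proves the middle estimate in \eqref{elim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Fix $r$. We let $n\to\infty$ first and $R\to\infty$ afterwards. By
Proposition~\ref{prop:elim} it suffices to study
\[
D_R(w)=\det\bigl(1+(n\Sigma_{[R]})^{-1}\mathsf M_R(w)\bigr)
=\sum_{I\subset\{1,\dots,R\}}\frac{\det\mathsf M_R(w)_I}{\prod_{i\in I}n\sigma_i},
\qquad |w|\le r .
\]
By Proposition~\ref{prop:edge} we may replace $\mathsf M_R(w)$ by
$V^\dagger\mathsf M_R(w)\bar V$, where $V$ is Haar distributed on
$\mathrm U(R)$ and independent of everything else. We work on an event, not
involving $V$, on which \eqref{elim} holds and $n\sigma_i\ge ci$ for all
$i\le R$. By Propositions~\ref{prop:local} and~\ref{prop:edge}, its probability
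is close to one when $c$ is small, uniformly for large $R$.

Haar measure is invariant under diagonal phases, so the terms of $D_R$ are
orthogonal in $L^2(dV)$. For $M\in\Sym_R$ and $|I|=k$, a net and \eqref{HW} give
\begin{equation}\label{corner}
\E_V\|(V^\dagger M\bar V)_I\|^{2k}\le\bigl(Ck\|M\|^2/R\bigr)^k .
\end{equation}
Since $\|\mathsf M_R(w)\|^2\le C_rR$, the term indexed by $I$ has second moment
at most $(C_r|I|)^{|I|}\prod_{i\in I}(ci)^{-2}$. By \eqref{summable}, the terms
with $I\not\subset\{1,\dots,k\}$ are small in $L^2$ for large $k$, uniformly in
$R$, $n$ and $|w|\le r$.

Now fix $k$. By \eqref{corner}, the $k\times k$ corner of
$V^\dagger\mathsf E_R(w)\bar V$ is $O(R^{-1/2})$ in $L^2$. For the linear term we
may assume that $\Gamma_{[R]}=\diag(c_1,\dots,c_R)$, with $c_l\ge0$. By
\eqref{elim}, $\max c_l^2\le CR$ and
$R^{-2}\sum c_l^2\to v:=\pi\varrho(z_0)/\m^2$. The first $k$ columns of $\bar V$
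can be written as $R^{-1/2}(g_{li})$ times a $k\times k$ matrix that tends to
the identity, where the $g_{li}$ are independent standard complex Gaussians.
Lindeberg's theorem gives
\[
\Bigl(\frac1R\sum_{l\le R}c_l\,g_{li}\,g_{lj}\Bigr)_{i,j\le k}
\ \Longrightarrow\ \sqrt v\,G_{[k]} ,
\]
with the limit independent of the singular values. By
Proposition~\ref{prop:edge}, the sum over $I\subset\{1,\dots,k\}$ converges in
law to
\[
\det\bigl(1+\sqrt{\pi\varrho(z_0)}\,w\,\diag(s_1,\dots,s_k)^{-1}G_{[k]}\bigr).
\]
Let $k\to\infty$, and choose $R=R(n)\to\infty$ slowly enough. By Cauchy's
formula, $D_R(w)$ converges in law to $\zeta(\sqrt{\pi\varrho(z_0)}\,w)$,
locally uniformly in $|w|<r$. Since $\zeta(0)=1$, Hurwitz's theorem gives the
convergence of the zeros. The radius $r$ was arbitrary.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:iid}]
In case (a), let $X$ be the given matrix and $A(z)=-z$. The Hessian bound in
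(H1) follows from the one on $V$. The entries of $\nabla F(X)$ on and above the
diagonal are independent, and are distributed as constant multiples of
$\nabla V(x)/\sqrt n$. The variable $\nabla V(x)$ is centred, and it has a finite
fourth moment because $|\nabla V(x)|\le C(1+|x|)$. The Bai--Yin
theorem~\cite{BS}, applied to real and imaginary parts, bounds $\|X\|$ and
$\|\nabla F(X)\|$. In case (b), let $X$ be the Gaussian component and put the
rest of the matrix into $A$.

In both cases the real and imaginary parts of the full matrix are Wigner
matrices with uncorrelated entries of equal variance. By the moment method, the
matrix converges in $*$-distribution to a circular element. So $\nu_z$ is the
same as for the Ginibre ensemble. In particular, the limit of $h(\eta)$ solves
$h=(h+\eta)/((h+\eta)^2+|z|^2)$ and tends to $\sqrt{1-|z|^2}$ as $\eta\to0$.
Also $\varrho=1/\pi$ for $|z|<1$, see~\cite{BS}. Thus (H3) holds near $z_0$, and
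Theorem~\ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cavity}]
\emph{The macroscopic law.} We can write $\mathcal U=Oe^{\mathrm i\Theta}O^T$,
where $O$ is Haar orthogonal and independent of the diagonal matrix $\Theta$.
Hence $\mathcal U$ converges to a Haar unitary that is free from the projection
onto the first $n$ coordinates~\cite{CS}. The limit of $T$ is an $R$-diagonal
element, whose Brown measure~\cite{HL} has the density
\begin{equation}\label{rhoT}
\varrho_T(z)=\frac\mu{\pi(1-|z|^2)^2},\qquad |z|^2<\frac1{1+\mu}.
\end{equation}
The limiting symmetrized singular value distribution of $T-z$ is the free
convolution of that of $T$ with $\frac12(\delta_{|z|}+\delta_{-|z|})$. For $|z|$
in a compact subset of the open interval between the inner and outer radii of
the Brown measure, the Stieltjes transform of this convolution is bounded above
and below in modulus on $\mathrm i(0,1]$, see~\cite[Theorem 2.2]{BES}. The radii
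here are $0$ and $(1+\mu)^{-1/2}$. As in \eqref{counting}, this gives (H3) for
$T-z$ near $z_0$.

\emph{The smaller block.} Let $X$ be the smaller of the blocks $T$ and $\alpha$,
and let $d=\min(n,N)$. It has the density~\cite{Forrester}
\[
\mathrm{const}\cdot\det(1-XX^\dagger)^{(|N-n|-1)/2}\quad\text{on }\|X\|<1,
\]
and $\|X\|\to r_+=2\sqrt\mu/(1+\mu)<1$ in probability, by the convergence of the
upper edge of the Jacobi ensemble. We modify this law so that (H1) holds. Fix
$r_+<r_1<r_2<1$. Write the density as $\exp(-d\sum_i\psi(\sigma_i))$, and
replace $\psi$ beyond $r_2$ by its second order Taylor polynomial at $r_2$. The
even extension of the new function satisfies $c\le\psi''\le C$. Therefore
$F=\sum_i\psi(\sigma_i)$ satisfies $c\le\nabla^2F\le C$, and
$\|\nabla F\|\le C\|X\|$.

Let $H(t)$ be the probability that $\|X\|\le t$ under the new law. The two laws
agree when conditioned on $\|X\|\le r_2$, so $H(r_1)/H(r_2)\to1$. By
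Pr\'ekopa's theorem $H$ is log-concave, and hence $H(r_2)/H(t)\to1$ for every
fixed $t>r_2$. The new law is centred and uniformly log-concave, so
concentration of measure and a net give $H(t)\to1$ for some fixed $t$. Thus
$H(r_2)\to1$. The two laws are within $o(1)$ in total variation, and the new one
satisfies (H1) in dimension $d$.

If $\mu>1$, we take $X=T$ and $A(z)=-z$. Since
$\pi n\varrho_T(z_0)\sim N/(1-|z_0|^2)^2$, Theorem~\ref{thm:general} gives the
result.

\emph{The case $\mu<1$.} Now $X=\alpha$. The unitarity of $\mathcal U$ gives
\[
b=b_0(1-\alpha^\dagger\alpha)^{1/2},\qquad T=T_0-b_0\alpha^\dagger b_0^T ,
\]
where $b_0$ is an $n\times N$ isometry and $T_0$ is symmetric, with
$T_0\bar b_0=0$ and $T_0T_0^\dagger=1-b_0b_0^\dagger$. The group $\mathrm U(n)$
acts transitively on such pairs, by $(b_0,T_0)\mapsto(ub_0,uT_0u^T)$. This action
fixes $\alpha$ and preserves the law of $\mathcal U$. So $(b_0,T_0)$ is
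independent of $\alpha$. Put
\[
A(z)=z\,b_0^T(1-zT_0)^{-1}b_0 .
\]
This is \eqref{model} for a symmetric unitary matrix with $\alpha=0$, so it is
a symmetric contraction for $|z|<1$. Thus (H2) holds. The Woodbury formula gives
\begin{equation}\label{woodbury}
S(z)=(1-\alpha\alpha^\dagger)^{-1/2}\bigl(\alpha+A(z)\bigr)
\bigl(1+\alpha^\dagger A(z)\bigr)^{-1}(1-\alpha^\dagger\alpha)^{1/2}.
\end{equation}
Consider also the matrix $\mathcal U\diag(z,1)-\diag(1,0)$. Its Schur complement
with respect to the block $zT-1$ is $S(z)$. After multiplication on the left by
$\mathcal U^\dagger$ it is block triangular, with diagonal blocks $z-\bar T$ and
$1$. Put $Y(z)=\alpha+A(z)$. On the event $\|\alpha\|\le r_2$ we conclude that
\begin{equation}\label{equiv}
Y(z)\oplus1_n=L_1(z)\bigl((z-\bar T)\oplus1_N\bigr)L_2(z),
\end{equation}
where $L_1,L_2$ and their inverses are holomorphic and uniformly bounded near
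$z_0$. The zeros of $\det Y$ are thus the eigenvalues of $\bar T$, and $\bar T$
has the same law as $T$.

Solving \eqref{woodbury} for $Y$ gives
$Y=(1-\alpha\alpha^\dagger)^{1/2}S(1-\alpha^\dagger S)^{-1}
(1-\alpha^\dagger\alpha)^{1/2}$. This is a norm convergent series in the blocks
of $\mathcal U$ and their adjoints, so its singular value distribution
converges. By \eqref{equiv}, the singular values of the two direct sums agree up
to bounded factors. This transfers the bounds in (H3) from $T-z$ to $Y$. It also
shows that the sums $\sum_i\log\max(\sigma_i,\eta)$ for $Y(z)$ and for
$z-\bar T$ differ by the harmonic function $\log|\det L_1L_2|$, up to an error
$O(n\eta)+o(n)$. Divide by $n$, let $n\to\infty$, and then let $\eta\to0$. Taking
Laplacians gives $\mu\varrho=\varrho_T$. Theorem~\ref{thm:general}, in dimension
$N$, completes the proof.
\end{proof}

\section{Conclusions and remarks}

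We have constructed the bulk point process of class AI$^\dagger$ and proved
that it describes the resonances of a chaotic cavity with time reversal symmetry
and many channels. The same process appears for complex symmetric matrices with
independent entries. It is determined by the hard edge of the Laguerre ensemble
at $\beta=1$ and an independent symmetric Gaussian array, and its repulsion is
weaker than that of the Ginibre process by a logarithm.

Some cases are not covered. Theorem~\ref{thm:cavity} keeps the ratio $N/n$ of
order one. In the regime of~\cite{BFB,CMSV} one sends $n\to\infty$ before
$N\to\infty$, and there the constant in (H1) diverges. We expect the same limit
but have not proved it. The value $\mu=1$ is excluded because the norm of the
smaller block tends to one. Theorem~\ref{thm:iid} does not include discrete
entries. We have not treated the edge of the spectrum, nor the self-dual class
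AII$^\dagger$. Finally, the representation \eqref{zeta} does not by itself give
closed formulae for the correlation functions of $\Xi$, and it would be
interesting to derive them from it.

\end{document}
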